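# Condensation of vortices in the 3d XY model: a disorder parameter with an exact threshold.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a vortex creation operator whose expectation value is nonzero if and only if $\beta<\beta_c$, and tends to zero continuously at $\beta_c$. The proof uses no small parameter. We also prove that the fixed-time operator proposed in 1996 has zero expectation value at every $\beta>0$, and that the helicity modulus is positive at all temperatures below the onset of long-range order.

## 1. Introduction

The transition of the three-dimensional XY model is usually described as a condensation of vortices. Di Cecio, Di Giacomo, Paffuti and Trigiante [1] tested this picture with an operator which adds a vortex on one time slice. From simulations they concluded that its vacuum expectation value (*vev*) is nonzero for $\beta<\beta_c$ and zero for $\beta>\beta_c$.

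In the dual description a vortex is a charged particle, and its field needs a dressing in the sense of Dirac. Dressed order and disorder fields were treated rigorously by Kennedy and King [2], Borgs and Nill [3], and Fröhlich and Marchetti [4]. Their results hold in regions of couplings away from the transition. Near the transition the evidence is numerical [5]. To our knowledge, no vortex operator of the 3d model has been proved to condense exactly up to $\beta_c$.

In this paper we construct such an operator. A change of operator is necessary, because the *vev* of ref. [1] turns out to vanish as a small power of the lattice size in the whole disordered phase. A related infrared problem is known in non-abelian gauge theories [6].

In sect. 2 we fix the notation and define the operator. In sect. 3 we state the results and prove them, treating in turn low $\beta$, high $\beta$ and the critical point.

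## 2. The creation operator and its flux.

Sites of $\mathbb Z^3$ are written $x=(x_0,\vec x)$, and $s_x=e^{i\theta_x}$. For a link field $A_{xy}=-A_{yx}$ and finitely supported couplings $0\le J_e\le\beta$, set

$$Z_J(A)=\int\prod_x\frac{d\theta_x}{2\pi}\,\exp\sum_eJ_e\cos(\Delta_e\theta-A_e),\qquad \mathcal F_J(A)=\ln\frac{Z_J(0)}{Z_J(A)},\tag{1}$$

where $\Delta_e\theta=\theta_y-\theta_x$ for $e=xy$. A subscript $\Lambda$ means $J=\beta$ on the links inside $\Lambda$ and $J=0$ elsewhere. We write $\Lambda_L=[-L,L]^3$. Expectations are taken at $A=0$ unless they carry a superscript $A$. Then $e^{-\mathcal F_\Lambda(A)}=\langle U(A)\rangle_\Lambda$, with

$$U(A)=\exp\Big(\beta\sum_e\big[\cos(\Delta_e\theta-A_e)-\cos\Delta_e\theta\big]\Big).$$

Quantities in infinite regions are limits over increasing finite subsets, and no subscript means $\mathbb Z^3$. The limits exist because correlations increase with $J$ [7], and so does $\mathcal F_J$ by eq. (7) below.

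Let $G(x,y)=\langle s_x\bar s_y\rangle$ and define

$$\chi=\sum_yG(0,y),\qquad \xi^{-1}=-\limsup_{y\to\infty}\frac{\ln G(0,y)}{|y|_\infty},\qquad m^2=\inf_yG(0,y).$$

The critical point is $\beta_c=\sup\{\beta:\chi<\infty\}$. Long-range order sets in at $\beta_m=\inf\{\beta:m>0\}\ge\beta_c$. The expected equality $\beta_m=\beta_c$ is listed as open in [8], and we do not assume it.

Put $\varphi(W)=\sum_{|u|_\infty=W}G_{\Lambda_W}(0,u)$. The Simon–Lieb–Rivasseau inequality [9] gives $G(0,y)\le\varphi(W)^{\lfloor|y|_\infty/W\rfloor}$. Its standard consequences are that $\xi<\infty$ exactly for $\beta<\beta_c$, and that $\xi\to\infty$ as $\beta\uparrow\beta_c$. It also gives

$$\varphi(W)\ge\tfrac12\qquad\text{for }1\le W\le\xi/2 .\tag{2}$$

For a closed path $\gamma$, let $A(\gamma)$ be the sum of $A$ along it. The flux $F_p$ through a plaquette is $A(\partial p)$ reduced to $(-\pi,\pi]$, and the flux energy is

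$$\mathcal E_\Lambda(A)=\sum_{p\subset\Lambda}(1-\cos F_p).$$

Let $\bar\theta(\vec x)$ be the polar angle about the axis $\vec x=(\frac12,\frac12)$. Let $a_e$ be the angle which a spatial link subtends at this axis, with $a_e=0$ on time links. Thus $a=\Delta\bar\theta$ mod $2\pi$.

We create a vortex with the field $A=fa$, where $f$ passes from 0 in the past to 1 in the future along the axis. Here $f$ depends on the time $t$ of the link and on the distance $r$ of its midpoint from the axis. We consider three operators $U(fa)$:

$$\begin{aligned}
\mu_0:&\quad f=1\ \text{ for }t>0,\qquad f=0\ \text{ for }t\le0,\\
\mu_C:&\quad f=\tfrac12+\tfrac12\,t/\sqrt{t^2+r^2},\\
\mu:&\quad f=\tfrac12+\tfrac12\,\mathrm{sgn}(t)\,\big(1-r^2/|t|^{2\alpha}\big)_+,\qquad \tfrac12<\alpha<1 .
\end{aligned}\tag{3}$$

In the last line $f=\frac12$ at $t=0$. In all three cases a total flux of modulus $2\pi$ crosses the surface of every large cube about the origin, so each operator is the source of one vortex line.

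The change of variables $\theta\to\theta+\bar\theta$ at $t>0$ shows that $\mu_0$ replaces $\cos\Delta_0\theta$ by $\cos(\Delta_0\theta+\bar\theta)$ on one slice. This is the compact operator of ref. [1], eq. (13), with the overall sign of the exponent taken so that it shifts the action. The operator $\mu_C$ has the isotropic Coulomb dressing.

The operator $\mu$ is our disorder parameter. It sends a flux $\pi$ into each half of the region $r\le|t|^\alpha$.

Two facts about the flux energy will be needed.

1) For $\mu_0$ the fluxes are $\pm a_e$ on one slice, so
$$\mathcal E_{\Lambda_L}=\pi\ln L+O(1).\tag{4}$$
Any vortex source whose flux stays in finitely many slices has $\mathcal E=\infty$. Indeed, on the surface of $\Lambda_n$ only $O(n)$ plaquettes share the flux $2\pi$, and they contribute at least $c/n$.

2) For $\mu$ the energy is finite. Put $w=|t|^\alpha$ and $h=\min(r^2/w^2,1)$. In each half space $A$ equals $\pm\frac12ha$, up to a gauge transformation. On a plaquette with $r\le w+2$, $h$ varies by $O(r/w^2)$ and $a=O(1/r)$. Moreover $a(\partial p)=0$, except on the axis, where $h=O(w^{-2})$. Hence $F_p=O(w^{-2})$ on $O(w^2)$ plaquettes per slice, and $F_p=0$ on the others. This gives
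$$\mathcal E\le C\sum_{t\ge1}t^{-2\alpha}<\infty .\tag{5}$$
For $\mu_C$ the same computation gives $F_p=O(|x|^{-2})$, and again $\mathcal E<\infty$.

A pair correlation such as $\langle\mu(x)\bar\mu(0)\rangle$ means $\langle U(A(\cdot-x)-A)\rangle$.

## 3. Correlation inequalities and results.

**Theorem 1.** *The* vev *$\langle\mu\rangle$ is nonincreasing in $\beta$, and*

$$\langle\mu\rangle>0\ \text{ for }\beta<\beta_c,\qquad\langle\mu\rangle=0\ \text{ for }\beta\ge\beta_c .$$

*For each $\zeta<(1-\alpha)/\alpha$ one has $\langle\mu\rangle\le\exp(-\xi^\zeta)$ when $\beta<\beta_c$ is close enough to $\beta_c$. In particular $\langle\mu\rangle$ is continuous at $\beta_c$. At every $\beta$, $\langle\mu(x)\bar\mu(0)\rangle\to\langle\mu\rangle^2$ as $x\to\infty$.*

**Theorem 2.** *For $0<\beta<\beta_c$ there are constants $0<c(\beta),C(\beta)<\infty$ such that, for every box $\Lambda$ and every field $A$,*

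$$c\,\mathcal E_\Lambda(A)\le\mathcal F_\Lambda(A)\le C\,\mathcal E_\Lambda(A).\tag{6}$$

*The lower bound holds for all $\beta>0$, and also on periodic lattices of even side.*

By eq. (4), $\langle\mu_0\rangle=0$ for all $\beta>0$, and for $\beta<\beta_c$ the finite-volume value $\langle\mu_0\rangle_{\Lambda_L}$ lies between two negative powers of $L$. By remark 2, $\langle\mu\rangle$ and $\langle\mu_C\rangle$ are positive for all $\beta<\beta_c$.

**Theorem 3.** *Let $\Gamma=\frac12\int_0^\beta m(b)^4\,db$, which is positive for all $\beta>\beta_m$.*

*(i) For $x=(0,X,0)$ with $X$ large,*
$$\langle\mu(x)\bar\mu(0)\rangle\le e^{-c\Gamma X^{1/\alpha}},\qquad\langle\mu_C(x)\bar\mu_C(0)\rangle\le e^{-c\Gamma X}.$$

*(ii) On the periodic lattice of even side $L\to\infty$, with the vortex at the centre,*
$$\rho\equiv\frac{d}{d\beta}\ln\langle\mu_0\rangle\le-\tfrac12\big(m^4-o(1)\big)L .$$

*(iii) On the same lattice let $\mathcal F(\vartheta)$ be the cost of a twist $\vartheta$ in one direction. The helicity modulus $\Upsilon_L=\mathcal F''(0)/\beta L$ satisfies $\liminf_L\Upsilon_L\ge\Gamma/\beta$.*

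### 3.1 Two tools.

*Duplicate variables* [7]. Take a copy $\theta$ in the field $A$ and an independent copy $\theta'$ in zero field. Write $\theta=u+v$ and $\theta'=u-v$, with $u,v$ integrated over the circle at each site. The joint weight is

$$\exp\sum_e2J_e\cos(\Delta_eu-A_e/2)\cos(\Delta_ev-A_e/2).$$

On expansion this is a positive combination of products $k(u)k(v)$ with $k$ real. Hence $(k,k')=\mathbb E\,[\,\overline{k(u)}\,k'(v)]$ is a positive semidefinite Hermitian form. With $j_e(u)=\sin(\Delta_eu-A_e/2)$,

$$D_e\equiv\frac{\partial\mathcal F_J(A)}{\partial J_e}=\langle\cos\Delta_e\theta\rangle_J-\langle\cos(\Delta_e\theta-A_e)\rangle_J^A=2(j_e,j_e)\in[0,2].\tag{7}$$

The positivity of $D_e$ is due to Messager, Miracle-Solé and Pfister [10]. It shows that $\mathcal F$ is nonnegative and increases with $\beta$ and with the volume. For disjoint regions $S_i$ it gives

$$\mathcal F(A)\ge\sum_i\mathcal F_{S_i}(A).\tag{8}$$

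*Random walks* [11]. Allow spins $\phi_x=\sqrt{\ell_x}\,s_x$ with $0\le\ell_x\le1$. This amounts to using the couplings $J^\ell_{xy}=J_{xy}\sqrt{\ell_x\ell_y}$. For an entire function $k(\phi,\bar\phi)$ one checks on monomials that

$$\int d\theta\;\bar\phi\,k\,\Big|_{|\phi|^2=\ell}=\int_0^\ell d\ell'\int d\theta\;\partial_\phi k\,\Big|_{|\phi|^2=\ell'} .$$

Acting on the Boltzmann weight, $\partial_{\phi_x}$ brings down $\frac12\sum_yJ_{xy}e^{iA_{xy}}\bar\phi_y$. Iteration gives a sum over paths,

$$\langle\bar s_xs_y\rangle^A_J=\sum_{\omega:x\to y}e^{iA(\omega)}z^A(\omega),\qquad z^A(\omega)=\int d\nu_\omega(\ell)\,\frac{Z_{J^\ell}(0)}{Z_J(0)}\;e^{\mathcal F_J(A)-\mathcal F_{J^\ell}(A)} .\tag{9}$$

The measure $\nu_\omega$ is positive, is independent of $A$, and has $\ell=1$ off the path. The iteration converges in finite volume, since $n$ visits to a site produce a simplex of volume $1/n!$. By (7), $z^A\ge z^0\ge0$.

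At $A=0$, lowering $\ell$ lowers the correlations. Expanding one factor of a four-point function therefore gives the Gaussian inequality, which holds also for coinciding points:

$$\langle\bar s_xs_y\bar s_{x'}s_{y'}\rangle_J\le G_J(x,y)G_J(x',y')+G_J(x,y')G_J(x',y).\tag{10}$$

### 3.2 Low $\beta$: proof of Theorem 2.

An isolated plaquette has partition function $\sum_nI_n(\beta)^4\cos nF_p$, where the $I_n$ are modified Bessel functions. Its cost is therefore at least $2I_1^4(1-\cos F_p)/\sum_nI_n^4$. The plaquettes split into 12 classes, each consisting of plaquettes with no common site. Applying (8) to the class of largest energy gives the lower bound, with $c=I_1^4/(6\sum_nI_n^4)$.

For the upper bound let $\beta<\beta_c$, and let $J\le\beta$ be supported in $\Lambda$.

*Length of the paths.* Mark $k$ steps of a path and cut it at those steps. Sum over the $k+1$ pieces, starting from the last. Each piece gives at most $\chi$, and each marked step at most $3\beta$. Thus, for paths with a given starting point,
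$$\sum_\omega\binom{|\omega|}{k}z^0(\omega)\le\chi(3\beta\chi)^k .$$
Defining $\kappa>0$ by $e^{3\kappa}=1+1/(6\beta\chi)$, we obtain

$$\sum_\omega e^{3\kappa|\omega|}z^0(\omega)\le2\chi .\tag{11}$$

*A conditional bound on $D_e$.* For $e=xy$, close a path $\omega:x\to y$ by the link $e$. This gives a loop $\gamma$ of length $n=|\omega|+1$. By (9) and $z^A\ge z^0$,

$$D_e=\sum_\omega\big[z^0(\omega)-z^A(\omega)\cos A(\gamma)\big]\le\sum_\omega z^A(\omega)\big(1-\cos A(\gamma)\big).$$

Project $\gamma$ first on a plane and then on a line. This exhibits it as the boundary of at most $n^2$ oriented plaquettes, all in the smallest box containing $\gamma$. Hence

$$1-\cos A(\gamma)\le n^4e^{\kappa n}\Phi_e,\qquad\Phi_e=\sum_{p\subset\Lambda}e^{-\kappa\,\mathrm{dist}_\infty(e,p)}(1-\cos F_p).$$

Put $K=2\chi e^{3\kappa}\sup_nn^4e^{-\kappa n}$. From (9) and (11),

$$\text{if }\ \mathcal F_J-\mathcal F_{J^\ell}\le M+\kappa n\ \text{ for all paths in (9), then }\ D_e\le Ke^M\Phi_e .\tag{12}$$

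*Removing the condition.* Call a link good if $K\Phi_e\le\kappa/12\beta$, and bad otherwise. Let $\delta(b)$ be the maximum of $D_e$ over good links $e$ and over couplings $J\le b$ which vanish on bad links. The function $\delta$ is continuous on $[0,\beta]$, and $\delta(0)=0$.

Suppose that $\delta(b)\le\kappa/6\beta$. The couplings $J$ and $J^\ell$ differ on at most $6n$ links, by at most $\beta$ on each. So (12) applies with $M=0$, and it gives the better bound $\delta(b)\le\kappa/12\beta$. By continuity $\delta$ never exceeds $\kappa/12\beta$. Thus $D_e\le K\Phi_e$ for all couplings $J\le\beta$ which vanish on bad links.

Now switch on the good links first and the $N$ bad links afterwards. This gives

$$\mathcal F_\Lambda\le\beta K\sum_e\Phi_e+2\beta N,\qquad N\le\frac{12\beta K}{\kappa}\sum_e\Phi_e .$$

Since $\sum_e\Phi_e\le C\mathcal E_\Lambda$, eq. (6) follows. ∎

For arbitrary $J\le\beta$ the bad links change $\mathcal F$ by at most $2\beta N$. So (12) also gives, for every link,

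$$D_e\le Ke^{2\beta N}\Phi_e .\tag{13}$$

### 3.3 High $\beta$: proof of Theorem 3.

The next inequality plays the role which the Lebowitz–Pfister bound on the surface tension [12] plays in the Ising model.

**Lemma 1.** *On any finite graph, let $\gamma$ be a closed path without repeated links. Let $z$ be a site of $\gamma$, and $G_*=\min_{x\in\gamma}G_J(x,z)$. Then*

$$\sum_{e\in\gamma}D_e\ge\frac{G_*^2}{2|\gamma|}\big(1-\cos A(\gamma)\big).\tag{14}$$

*Proof.* We may assume $G_*>0$. Write $G_x=G_J(x,z)$ and $\psi_x=\langle s_x\bar s_z\rangle^A_J/G_x$. For $e=xy$ the duplicate variables give

$$G_xG_y\big(e^{-iA_e/2}\psi_y-e^{iA_e/2}\psi_x\big)=2i\,(k,j_e),\qquad k(u)=e^{-i(u_x+u_y-2u_z)} .$$

By (10), $(k,k)=\langle s_xs_y\bar s_z^2\rangle_J\le2G_xG_y$. By (7), $(j_e,j_e)=D_e/2$. The Schwarz inequality then yields

$$|\psi_y-e^{iA_e}\psi_x|^2\le\frac{4D_e}{G_xG_y}.$$

Since $\psi_z=1$, going once around $\gamma$ gives $|1-e^{iA(\gamma)}|\le2G_*^{-1}\sum_{e\in\gamma}\sqrt{D_e}$. Squaring and using the Schwarz inequality for the sum gives (14). ∎

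Take finitely many loops $\gamma_i$ with no common link. Integrate (14) over the coupling from 0 to $\beta$, and let $\Lambda\uparrow\mathbb Z^3$. The result is

$$\mathcal F(A)\ge\Gamma\sum_i\frac{1-\cos A(\gamma_i)}{|\gamma_i|}.\tag{15}$$

For (i) we apply (15) to spatial squares centred on the axis of one vortex.

For $\mu$, take times $0\le t\le(X/4)^{1/\alpha}$ and half-sides between $X/4$ and $X/2$. There are at least $cX^{1+1/\alpha}$ such squares. Each has length at most $4X$ and $A(\gamma)=\pm\pi$.

For $\mu_C$, take $\epsilon X\le t\le2\epsilon X$, with $\epsilon$ small and fixed, and half-sides between $t$ and $2t$. On these $cX^2$ squares $\frac23\le f\le\frac78$, while the other vortex contributes $O(\epsilon^2)$ to $A(\gamma)$. So $A(\gamma)$ stays away from $2\pi\mathbb Z$. This proves (i).

For (ii) and (iii) we first show that the periodic two-point function obeys

$$G_{\rm per}\big(0,(n,\vec0)\big)\ge m^2-o(1)\qquad\text{uniformly in }n.\tag{16}$$

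We use the infrared bound $\hat G_{\rm per}(k)\le C/\beta k^2$ for $k\ne0$ [13]. Average $G_{\rm per}(x,y)$ over $x,y$ in a fixed cube of side $l$. The average is at least $m^2-o(1)$, by monotonicity in $J$. By the infrared bound it is at most $L^{-3}\hat G_{\rm per}(0)+C/\beta l$. Since $l$ is arbitrary, $L^{-3}\hat G_{\rm per}(0)\ge m^2-o(1)$.

By the infrared bound again, the average of $G_{\rm per}(0,\cdot)$ over any time slice differs from $L^{-3}\hat G_{\rm per}(0)$ by $O(1/L)$. The transfer matrix is positive, so $G_{\rm per}(0,(n,\vec x))$ is a positive definite function of $\vec x$ and is largest at $\vec x=\vec0$. This proves (16).

Now apply (14) to the $L^2$ straight loops which wind in time. For $\mu_0$ they have $A(\gamma)=\pm\bar\theta(\vec x)$, and $\sum_{\vec x}\cos\bar\theta=0$ by symmetry. Since $\rho=-\sum_eD_e$, this gives (ii).

For a twist they have $A(\gamma)=\vartheta$. Integration over the coupling and Fatou's lemma give $\mathcal F(\vartheta)\ge(\Gamma-o(1))(1-\cos\vartheta)L$, with $o(1)$ independent of $\vartheta$. Letting $\vartheta\to0$ gives (iii). ∎

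### 3.4 The critical point: proof of Theorem 1.

Lemma 1 is too weak when $m=0$. We show instead that a flux $\pi$ through a slab has a definite cost whenever the spin correlations in the slab decay slowly. For twists on a torus, a statement of this kind is the Tomboulis–Yaffe inequality [14]. We need a local version. To get it we borrow the analytic continuation of the Reeh–Schlieder theorem [15].

Let $S=I\times\mathbb Z^2$, where $I$ consists of $2W+1$ consecutive times. Label the spins at the middle time by $\vec x$. Put $g(\vec x)=\langle s_{\vec0}\,\bar s_{\vec x}\rangle_S$ and $g(n)=g(n,0)$.

The state in $S$ has the symmetries of $\mathbb Z^2$. It is reflection positive in the planes $x_1=k$, $x_2=k$ and $x_1+x_2=k$ for integer $k$, because the sites of each plane separate its two sides [16]. The translations by $(2,0)$, $(0,2)$ and $(1,1)$ are products of two adjacent reflections. Each acts as a positive contraction in the corresponding Hilbert space. So $g(2k)$ is nonincreasing for $k\ge0$, and the Schwarz inequality gives

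$$g(\vec x)\le g(2k)\ \text{ if }x_1\ge2k,\qquad\langle s_{\vec0}\,\bar s_u\rangle_S^2\le g(2k)\ \text{ if }u\in S,\ u_1=k.\tag{17}$$

For a path of the dual square lattice, call its *cut* the field equal to $\pi$ on the spatial links which cross it, at all times in $I$. A *half flux of radius $R$* is a field $B=\sigma+\eta$. Here $\sigma$ is the cut of a half line starting at $(\frac12,\frac12)$, and $\eta$ is any field supported in $I\times[-R,R]^2$.

**Lemma 2.** *For every $\lambda>0$ there are $\epsilon>0$ and $R_0$, independent of $\beta>0$ and of $W$, with the following property. If $R\ge R_0$ is an integer and $g(50R)\ge\lambda\,g(2R)$, then every half flux of radius $R$ has $\langle U(B)\rangle_S\le1-\epsilon$.*

*Proof.* Otherwise there is a sequence of examples with $R\to\infty$, $\epsilon\to0$ and $\langle U(B)\rangle_S>1-\epsilon$. Put $P=s_{\vec0}\,\bar s_{\vec y}$ with $\vec y=(50R,0)$.

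*Step 1: a triangle inequality.* Let $O=1$ or $O=P$. In finite volume, expand the link weights in Fourier series. The coefficients $I_n(\beta)$ are positive. Hence $\langle U(A)O\rangle/\langle O\rangle$ is the characteristic function, evaluated at $A$, of a random integer current. It follows that

$$d_O(A)=\Big(1-\mathrm{Re}\,\frac{\langle U(A)O\rangle}{\langle O\rangle}\Big)^{1/2}\quad\text{satisfies}\quad d_O(A\pm A')\le d_O(A)+d_O(A').\tag{18}$$

*Step 2: four local fields.* Let $\vec r_1,\dots,\vec r_4$ be $(20R,3R)$, $(-3R,3R)$, $(-3R,-3R)$, $(20R,-3R)$, with cyclic indices. Let $\eta_j$ be the translate of $\eta$ by $\vec r_j$. Let $\sigma_j$ be the cut of the segment from $\vec r_j+(\frac12,\frac12)$ to $\vec r_{j+1}+(\frac12,\frac12)$. Define

$$B_j=\sigma_j+\eta_j-\eta_{j+1}.$$

Each $B_j$ has the same fluxes as a difference of two translates of $B$, so it is gauge equivalent to that difference. By (18), $1-\langle U(B_j)\rangle_S\le4\epsilon$.

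The sum $\sum_jB_j$ is the cut of a rectangle which encloses $\vec0$ but not $\vec y$. Flipping the spins inside the rectangle removes this cut and changes the sign of $P$. Therefore

$$\sqrt2=d_P\Big(\sum_jB_j\Big)\le\sum_jd_P(B_j).\tag{19}$$

We shall show that all four terms on the right tend to zero.

*Step 3: three sides.* The fields $B_1,B_2,B_3$ are separated from both spins of $P$ by the planes $x_2=R$, $x_1=-R$ and $x_2=-R$ respectively. Let $\Theta$ be the reflection in the relevant plane, and let $U=U(B_j)$. Since $\langle U\,\Theta U\rangle_S=\langle U(B_j+\Theta B_j)\rangle_S\le1$,

$$\langle(1-U)\,\Theta(1-U)\rangle_S\le2\big(1-\langle U\rangle_S\big)\le8\epsilon .$$

By (10) and (17), $\langle P\,\overline{\Theta P}\rangle_S\le2g(2R)^2$. The Schwarz inequality gives

$$|\langle(1-U)P\rangle_S|\le4\sqrt\epsilon\,g(2R).\tag{20}$$

Hence $d_P(B_j)^2\le4\sqrt\epsilon/\lambda\to0$ for $j=1,2,3$.

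*Step 4: the side between the two spins.* No plane separates $B_4$ from both spins, so we move it. Let $\tau$ be the translation by $(1,1)$, and set

$$Q(n)=\big\langle\big(1-U(\tau^nB_4)\big)P\big\rangle_S .$$

The field $B_4$ is supported in $I\times[19R,21R]\times[-4R,4R]$. For $n\ge6R$ its translate lies in $x_2\ge2R$. Step 3 then applies, and $|Q(n)|\le4\sqrt\epsilon\,g(2R)$.

Put $q=x_1+x_2$. Work in the Hilbert space of the reflection in $q=0$, which is generated by bounded local functions $k$ of the spins in $q\ge0$. Let $T$, with $0\le T\le1$, represent $\tau$. The field $\tau^{-7R}B_4$ lies in $R\le q\le11R$. Define

$$Vk=U(\tau^{-7R}B_4)\;\tau^{6R}k .$$

The adjoint $V^*$ has the same form, with the field reflected in $q=6R$. Thus the matrix element of $(V^*V)^l$ in the vector $k$ is the expectation of two copies of $k$ times a single factor $U(A')$. Since $U(A')\ge0$ and $\langle U(A')\rangle_S\le1$, it is at most $\|k\|_\infty^2$. The iterated Schwarz inequality gives

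$$\|Vk\|\le\|k\|^{1-2^{-i}}\,\|(V^*V)^{2^{i-1}}k\|^{2^{-i}}\le\|k\|^{1-2^{-i}}\,\|k\|_\infty^{2^{-i}} .$$

Letting $i\to\infty$ shows that $V$ is well defined and that $\|V\|\le1$.

Now cut the slab at $q=2R$, $14R+2n$, $26R+2n$ and $48R$. For $-6R<n<11R$ this gives

$$Q(n)=\big\langle\Psi\big|\,T^{6R+n}\,(T^{6R}-V)\,T^{11R-n}\,\big|\Psi'\big\rangle .\tag{21}$$

The vectors $\Psi$ and $\Psi'$ represent the two spins, which sit at $q=0$ and $q=50R$. Both have squared norm $g(2R,2R)$, which is at most $g(2R)$ by (17).

By the spectral theorem, (21) extends analytically in $n$. So $Q(Rz)/g(2R)$ is analytic and bounded by 2 in the strip $-6<\mathrm{Re}\,z<11$. Its modulus is at most $4\sqrt\epsilon$ at the points of $[6,7]$ which are multiples of $1/R$.

By Montel's theorem, these functions form a normal family along our sequence. Every limit vanishes on $[6,7]$, and hence identically. Thus $Q(0)/g(2R)\to0$, and $d_P(B_4)^2\le|Q(0)|/\lambda g(2R)\to0$. This contradicts (19). ∎

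*Proof of Theorem 1.* Monotonicity in $\beta$ follows from (7). Positivity for $\beta<\beta_c$ follows from (5) and (6).

For the upper bound fix $\alpha<\alpha'<1$. Let $H$ be a large integer such that $W=\lceil H^{\alpha'}\rceil\le\xi/2$. The times $1\le t\le H$ contain $\lfloor H/(2W+1)\rfloor$ disjoint slabs of the kind considered above.

Write $A=\frac12a+(f-\frac12)a$. The field $\frac12a$ equals $\frac12\Delta\bar\theta$, except for a jump of $\pm\pi$ across the branch cut of $\bar\theta$. So in each slab $A$ is gauge equivalent to a half flux of radius $R$, for every $R\ge R_1=\lceil H^\alpha\rceil+1$.

We next find a radius at which Lemma 2 applies. By (2) and cubic symmetry there is a site $u$ with $u_1=W$ and $G_{\Lambda_W}(0,u)\ge cW^{-2}$. A copy of $\Lambda_W$ fits in the slab, so (17) gives

$$g(2W)\ge cW^{-4}.$$

Put $R_{k+1}=25R_k$. For large $H$, at least $c(\alpha'-\alpha)\ln H$ values of $k$ have $R_{k+1}\le W$. The product of the ratios $g(50R_k)/g(2R_k)$ over these values telescopes, and is at least $g(2W)\ge cH^{-4}$. Hence one ratio is at least a constant $\lambda>0$ which depends only on $\alpha$ and $\alpha'$.

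Lemma 2 now gives $\mathcal F_S\ge\epsilon$ in each slab. By (8),

$$-\ln\langle\mu\rangle\ge c\,H^{1-\alpha'},\tag{22}$$

with $c$ and the lower limit on $H$ independent of $\beta$.

If $\beta\ge\beta_c$, then $\xi=\infty$. We may let $H\to\infty$, so $\langle\mu\rangle=0$.

If $\beta<\beta_c$ and $\xi$ is large, take $H=\lfloor(\xi/4)^{1/\alpha'}\rfloor$. Choosing $\alpha'$ so that $(1-\alpha')/\alpha'>\zeta$ gives $\langle\mu\rangle\le\exp(-\xi^\zeta)$.

It remains to prove the cluster property. Keep only the links in the two boxes $\Lambda_L$ and $x+\Lambda_L$. As $x\to\infty$, the flux of each vortex through the other box tends to zero. The cost of the two boxes therefore tends to $2\mathcal F_{\Lambda_L}(A)$. By (8),
$$\limsup_{x\to\infty}\langle\mu(x)\bar\mu(0)\rangle\le\langle\mu\rangle^2 ,$$
which settles the case $\beta\ge\beta_c$.

For $\beta<\beta_c$ use $1-\cos(F-F')\le2(1-\cos F)+2(1-\cos F')$. Together with (5), this bounds the number $N$ of bad links of the pair field uniformly in $x$. It also shows that the sum of $\Phi_e$ over the links outside the two boxes tends to zero as $L\to\infty$, uniformly in $x$. By (13), so does the cost of switching these links on. Hence the limit equals $\langle\mu\rangle^2$. ∎

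## 4. Concluding remarks.

The operator $\mu$ of eq. (3) creates one vortex. Its *vev* is nonzero precisely when the correlation length is finite, and it goes to zero continuously at $\beta_c$. This proves the condensation of vortices advocated in ref. [1], on the whole temperature axis.

The flux of the vortex must spread in Euclidean time, since by Theorem 2 no operator $U(A)$ that creates a vortex at a fixed time has a nonzero *vev*. At the lowest order of the high-temperature expansion, $\langle\mu_0\rangle$ decays with the exponent $\pi\beta^4/8$, which is about $0.003$ at $\beta=0.3$. So slow a decay would be hard to see on the lattices of ref. [1].

The way in which the *vev* vanishes depends on the dressing. Ours vanishes faster than any power of $\xi^{-1}$, and we do not obtain a critical index such as the $\delta$ of ref. [1]. A power law is expected for the scale-invariant operator $\mu_C$. For that operator we have proved condensation for all $\beta<\beta_c$ and exponential decay for all $\beta>\beta_m$. Its behaviour on $[\beta_c,\beta_m]$, presumably a single point, remains open.
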